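\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bdl}{\boldsymbol\delta}
\newcommand{\dind}{\mathrel{\perp\!\!\!\perp}}
\newcommand{\alg}[1]{\overline{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\trd}{trd}
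\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\cell}{cell}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title{Non-expansion in birational maps and algebraic correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the higher-dimensional Elekes-Szabó problem for the action of $\Bir(X)$ on any complex variety $X$, and more generally for families of finite correspondences: non-expansion comes from nilpotent algebraic groups. This answers a question of Bays and Zou.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an irreducible quasi-projective complex variety, and let $\mathcal F\subseteq\Bir(X)$ be a \emph{bounded family} of birational maps, meaning that their graphs form a constructible family. Examples are the polynomial automorphisms of $\C^n$, or the Cremona transformations of $\mathbb P^n$, of degree at most $d$. For finite $F\subseteq\mathcal F$ and $A\subseteq X$, let $F*A$ be the set of those values $f(a)$, with $f\in F$ and $a\in A$, which are defined. We ask when $|F*A|\le|A|^{1+\eta}$ can hold with $\eta$ small.

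Under strong general position assumptions, problems of this kind are governed by commutative algebraic groups \cite{ES,BB,BZ1}. Under weak assumptions nilpotent groups appear, and they account for all examples in which $\mathcal F$ lies in an algebraic group to begin with \cite{BGT,BDZ1,BDZ2}. Bays and Zou asked whether they account for all examples \cite[Question~7.5]{BZ1}. In \cite{BZ2} they proved this for $\Aut(\C^2)$: if $|A|^\eps\le|F|\le|A|^{1/\eps}$, and no curve of low complexity contains more than $|A|^{1-\eps}$ points of $A$, then a non-expanding $F$ has a large part in a coset of a nilpotent algebraic subgroup. Their proof depends on Jung's amalgam decomposition, and leaves open even the plane Cremona group.

We prove the statement for every variety, under weaker hypotheses. By \emph{complexity} we mean any measure, such as degree, which is bounded precisely on subsets of constructible families. Subvarieties may be reducible.

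\begin{theorem}\label{t:bir}
For every bounded family $\mathcal F\subseteq\Bir(X)$ and every $\eps>0$ there is $\eta>0$ with the following property. Suppose $F\subseteq\mathcal F$ and $A\subseteq X$ are finite, $|A|\ge\frac1\eta$, and
\begin{enumerate}[(i)]
\item $|A\setminus Z|\ge|A|^{1-\eta}$ for every subvariety $Z\subsetneq X$ of complexity $\le\frac1\eta$;
\item $|F*A|\le|A|^{1+\eta}$.
\end{enumerate}
Then $F$ is covered by at most $|A|^\eps$ left cosets of connected nilpotent algebraic subgroups of $\Bir(X)$, all of complexity $\le\frac1\eta$. If $\mathcal F\subseteq\Aut(\C^n)$, the subgroups can be taken in $\Aut(\C^n)$.
\end{theorem}

In particular, suppose the general members of an irreducible family $(f_z)_{z\in Y}$ do not lie in a single such coset. Then $\{f_z:z\in B\}$ expands every large $A$ satisfying (i), provided that each proper subvariety of $Y$ of low complexity contains less than a proportion $|A|^{-\eps}$ of $B$. This is the counterpart in all dimensions of the Elekes-Rónyai statement \cite[Theorem~1.2]{BZ2}.

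Nothing is assumed about $|F|$, and (i) allows half of $A$ to lie on a hypersurface. Some condition like (i) is necessary. If all but $|A|^{1-c}$ points of $A\subseteq\C^2$ lie on the line $y=0$, then a set $F$ of $|A|^c$ generic maps $(x,y)\mapsto(x+sy,ty)$ satisfies $|F*A|\le2|A|$, yet no coset of a nilpotent group contains three of them. Nor can the class of groups be narrowed, since every connected nilpotent algebraic group has approximate subgroups in weak general position \cite{BDZ1}.

The question of Bays and Zou concerns arbitrary finite correspondences, for which no ambient group is given. We answer it in that generality.

\begin{definition}\label{d:nilp}
Let $X,Y,X'$ be irreducible varieties. A \emph{family of correspondences} is an irreducible variety $V\subseteq X\times Y\times X'$ whose projections to $X\times Y$ and $Y\times X'$ are dominant and generically finite. Let $(a,g,b)$ be a generic point of $V$ over an algebraically closed field of definition $k$. We call $V$ \emph{nilpotent} if there are
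\begin{itemize}
\item a connected nilpotent algebraic group $G$ acting faithfully on an irreducible variety $W$, all over $k$, and
\item a generic $w\in W$, and an element $\gamma\in G$ algebraic over $k(g)$,
\end{itemize}
such that, over $k$, $a$ is interalgebraic with $w$ and $b$ with $\gamma*w$.
\end{definition}

\begin{theorem}\label{t:ES}
Let $V$ be a family of correspondences over $\C$ which is not nilpotent, and let $V^\circ$ be the open subset on which both projections are quasi-finite. For every $\eps>0$ there is $\eta>0$ with the following property. Suppose $N\ge\frac1\eta$, and $A\subseteq X$, $B\subseteq Y$, $A'\subseteq X'$ satisfy
\begin{enumerate}[(i)]
\item $|A|,|A'|\le N$ and $|B|\le N^{1/\eps}$;
\item $|A\cap Z|\le N^{1-\eps}$ and $|B\cap Z'|\le N^{-\eps}|B|$ for all subvarieties $Z\subsetneq X$ and $Z'\subsetneq Y$ of complexity $\le\frac1\eta$.
\end{enumerate}
Then $|V^\circ\cap(A\times B\times A')|\le N^{1-\eta}|B|$.
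\end{theorem}

Both results are deduced from Theorem~\ref{t:main}, which is stated using pseudofinite dimensions. As in \cite{BZ2}, we obtain no explicit value of $\eta$.

The proof studies the Lie algebra of vector fields generated by the family. In Section~\ref{s:nilp} we show that it is nilpotent, by using polynomial partitioning to build cubes of nearby points. For automorphisms of affine varieties, algebraicity could then be obtained from \cite{CKRS}. For birational maps, as observed there, nilpotence is not enough: the maps $(x,y)\mapsto(x,y+\frac1{x-t})$ commute, but lie in no algebraic group. We exclude such families in Sections~\ref{s:BP} and~\ref{s:main}, by means of an entropy inequality of Bombieri-Pila type.

\section{The Lie algebra of a family of correspondences}\label{s:alg}

Let $k$ be a countable algebraically closed field of characteristic $0$. An \emph{algebraic triangle} over $k$ is a generic point $(a,g,b)$ of a family of correspondences $V\subseteq X\times Y\times X'$ between affine varieties over $k$. Equivalently, $g$ is algebraically independent from each of $a$ and $b$, and these are interalgebraic over $k(g)$. Nilpotence of $V$ is unaffected by extending $k$, because witnessing data over a larger field can be spread out over a $k$-variety and specialised at a general $k$-point. We write $\loc$ for the locus of a tuple over an algebraically closed field. The \emph{code} of a variety is a tuple generating its field of definition.

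We embed the countable fields in play into $\C$, so as to use analytic language. Near $(a,g,b)$, the variety $V$ is the graph of a holomorphic family of local biholomorphisms $f_t$ from $X$ to $X'$, with $t\in Y$. Each $v\in T_tY$ gives a vector field near $a$,
\[\zeta_v:=(df_t)^{-1}\,\partial_vf_t .\]
Fix a transcendence basis among the co-ordinates on $Y$, with dual vector fields $\partial_1,\dots,\partial_D$.

\begin{definition}
The \emph{Lie algebra} $\g$ of the triangle is the complex Lie algebra generated by the Taylor coefficients at $t=g$ of $\zeta_{\partial_1},\dots,\zeta_{\partial_D}$. The \emph{rank} of a set of vector fields is the dimension of the span of their values at $a$. The \emph{abelian rank} of the triangle is $\rk\g-\rk[\g,\g]$.
\end{definition}

Put $k_1:=\alg{k(g)}$ and $E:=\alg{k_1(a)}$. As $a$ is generic over $k_1$, we may identify $E$ with the field of germs at $a$ of algebraic functions defined over $k_1$. The generators of $\g$ are then $k_1$-derivations of $E$. Let $\g_1$ be the Lie algebra they generate over $k_1$, so that $\g=\C\g_1$. No non-zero element of $\g_1$ vanishes at $a$. The rank of a subset of $\g_1$ is the dimension of its $E$-span, and is constant near $a$. In particular, ranks and nilpotency class depend neither on the embedding into $\C$ nor on the choice of generic point.

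Since $\partial_v(f_t^{-1})=-\zeta_v\circ f_t^{-1}$, any function or form $h$ near $a$ satisfies
\begin{equation}\label{e:inv}
\mathcal L_uh=0\text{ for all }u\in\g\quad\Longrightarrow\quad(f_t)_*h\text{ is independent of }t .
\end{equation}

\begin{lemma}\label{l:jets}
If $(g,b)$ and $(g',b')$ have the same locus over $\alg{k(a)}$, then the Lie algebras of $(a,g,b)$ and $(a,g',b')$ have the same $N$-jets at $a$, for every $N$.
\end{lemma}
\begin{proof}
The $N$-jets of the generators span the same space as the $N$-jets of the fields $\zeta_{\partial_j}$ for $t$ near $g$. The latter are values of rational functions on the irreducible variety $\loc(g,b/\alg{k(a)})$, and the span of such values is the same on every non-empty open set. This proves the assertion for the spans of the generators. It passes to brackets, since a jet of a bracket is determined by jets of its entries.
\end{proof}

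\begin{lemma}\label{l:tangent}
Let $k'\supseteq k$ be algebraically closed, and suppose $g$ is generic in $Y$ over each of $k'(a)$ and $k'(b)$. Then $\g$ is tangent to $Z:=\loc(a/k')$, and restricts on $Z$ to the Lie algebra of $(a,g,b)$ over $k'$.
\end{lemma}
\begin{proof}
The triple is an algebraic triangle over $k'$ whose locus lies in $V$. So its local maps are the restrictions $f_t|_Z$, and these all map onto the germ of $\loc(b/k')$.
\end{proof}

Consider the germ at $(a,g,b,g,a,\dots)$ of the set of sequences $(x_0,t_1,x_1,\dots,t_l,x_l)$ with $x_i=f_{t_i}(x_{i-1})$ for odd $i$ and $x_i=f_{t_i}^{-1}(x_{i-1})$ for even $i$. Its Zariski closure is a component of a fibre product of copies of $V$, so is defined over $k$. We call a generic point of it a \emph{chain}. In a chain, $x_i,t_1,\dots,t_l$ are independent for each $i$. Each triple $(x_{i-1},t_i,x_i)$, reversed if $i$ is even, is generic in $V$, and a segment starting at an even index is again a chain.

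\begin{lemma}\label{l:rank}
Let $k':=\alg{k(a)}\cap\alg{k(b)}$. Then $\rk\g=\trd(a/k')$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:tangent} we may assume $k'=k$. Take a chain of even length $l>\dim X$. The numbers $\trd(x_l/k(x_i))=\trd(x_l/k(x_0,\dots,x_i))$ are non-increasing in $i$, so the values at some $i$ and $i+1$ agree. The locus of $x_l$ over $\alg{k(x_0,\dots,x_{i+1})}$ is then defined over $\alg{k(x_i)}\cap\alg{k(x_{i+1})}=k$. Hence $(x_0,x_l)$ is generic in $X^2$.

If $\rk\g<\dim X$, then by the Frobenius theorem $\g$ kills some non-constant holomorphic function $h$ near $a$. By \eqref{e:inv} we have $h(x_0)=h(x_l)$ throughout the germ defining the chain. This is impossible, since the image of that germ in $X^2$ has interior.
\end{proof}

\begin{lemma}\label{l:forms}
Let $e$ be the abelian rank. After replacing $k$ by $\alg{k(a)}\cap\alg{k(b)}$, and each of $a,g,b$ by an interalgebraic tuple, there are closed rational $1$-forms $\alpha_i$ on $X$, $\beta_i$ on $X'$ and $\theta_i$ on $Y$, for $1\le i\le e$, defined over $k$, such that $\beta_i-\alpha_i=\theta_i$ on $V$ and the $\theta_i$ are linearly independent over the constants.
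\end{lemma}
\begin{proof}
By the previous two lemmas, the change of $k$ preserves $e$ and makes $\g_1$ span $\Der(E/k_1)$. Let $\mathcal D$ be the $E$-span of $[\g_1,\g_1]$. Choose $v_1,\dots,v_e\in\g_1$ forming a basis modulo $\mathcal D$, and let $\alpha_1,\dots,\alpha_e$ be the dual forms vanishing on $\mathcal D$.

For $u,v\in\g_1$, bracketing $v-\sum\alpha_i(v)v_i\in\mathcal D$ with $u$ gives $\sum u(\alpha_i(v))v_i\in\mathcal D$. So each $\alpha_i(v)$ is constant. Since also $\alpha_i([u,v])=0$, the form $\alpha_i$ is closed, and $\mathcal L_u\alpha_i=0$. By \eqref{e:inv}, $\beta_i:=(f_t)_*\alpha_i$ is independent of $t$. Moreover $\theta_i(v):=\alpha_i(\zeta_v)$ defines a form on $Y$, and differentiating $f_t(x)$ shows that $\beta_i=\alpha_i+\theta_i$ on $V$. In particular $\theta_i$ is closed. If $\sum c_i\theta_i=0$, then $\sum c_i\alpha_i$ kills the generators of $\g$ as well as $[\g,\g]$, so $c=0$.

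All these germs are algebraic. They therefore become rational on generically finite covers of $X,Y,X'$, and the identities hold on a component of the preimage of $V$ which dominates $V$. Specialise these data to $k$, and lift $(a,g,b)$ to that component.
\end{proof}

\subsection{Nilpotent Lie algebras}

We use Hrushovski's group configuration theorem in the following form.

\begin{fact}[{\cite[Theorem~5.4.5]{Pi}, \cite[Theorem~3.1]{BB}}]\label{f:gc}
Let $c_{ij}$, for $0\le i<j\le3$, be tuples. Suppose that for $i<j<h$ each of $c_{ij},c_{jh},c_{ih}$ is algebraic over $k$ and the other two, and that all other triples are independent over $k$. Then, after an independent extension of $k$, there are a connected algebraic group $G$ and independent generics $\gamma_1,\gamma_2\in G$ such that $c_{01},c_{12},c_{02}$ are interalgebraic with $\gamma_1,\gamma_2,\gamma_2\gamma_1$ respectively.
\end{fact}

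\begin{lemma}\label{l:group}
Suppose $\g$ is finite-dimensional and nilpotent of class $c$.
\begin{enumerate}[(i)]
\item $V$ is nilpotent, with a group of class at most $c$.
\item Suppose $X'=X$ and $b=\gamma(a)$, where $\gamma\in\Bir(X)$ is defined over $k(g)$. Then $\gamma$ lies in a left coset, defined over $k$, of a connected nilpotent algebraic subgroup of $\Bir(X)$. This subgroup consists of words of bounded length in the $k$-conjugates of $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
The algebra $\g$ integrates to a local action of a Lie group, which contains $f_g^{-1}f_t$ for $t$ near $g$. So the map $x_0\mapsto x_l$ in the germ defining a chain depends on $t_1,\dots,t_l$ through at most $\dim\g$ holomorphic parameters. The Zariski closure of its graph is $\loc(x_0,x_l/\alg{k(t_1,\dots,t_l)})$, so the code $c_l$ of this variety satisfies $\trd(c_l/k)\le\dim\g$. Now $c_l$ is independent from $t_{l+1}$ and algebraic over $k(c_{l+1},t_{l+1})$, so $\trd(c_l/k)$ is non-decreasing in $l$. Fix an even $l>0$ at which it has reached its final value $N$.

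(i) Take a chain of length $3l$. Put $z_i:=x_{il}$, and let $c_{ij}$ be the code of the locus of $(z_i,z_j)$ over $\alg{k(t_1,\dots,t_{3l})}$. Each $c_{ij}$ has transcendence degree $N$, and composing correspondences shows that each of $c_{ij},c_{jh},c_{ih}$ is algebraic over the other two. Any other triple is therefore interalgebraic with the independent triple $(c_{01},c_{12},c_{23})$, so is itself independent. Take $G,\gamma_1,\gamma_2$ from Fact~\ref{f:gc}, and set
\[Z_0:=\loc(\gamma_2\gamma_1,z_2/\alg{k(z_0)}),\qquad Z_1:=\loc(\gamma_2,z_2/\alg{k(z_1)}).\]
Both have dimension $N$, and both remain the loci of these tuples over $\alg{k(z_0,z_1,\gamma_1)}$. Hence $Z_1=\gamma_1*Z_0$, where $\gamma\in G$ acts on subvarieties of $G\times X$ by multiplying the first co-ordinate on the right by $\gamma^{-1}$.

Let $w_i$ be the code of $Z_i$. The tuple $(\gamma_2,z_2)$ is independent from $z_1$ over $k(w_1)$, and $z_1$ is algebraic over it. So $w_1$ is interalgebraic with $z_1$, and likewise $w_0$ with $z_0$. As $w_1=\gamma_1*w_0$ with $\gamma_1$ generic over $w_0$, the generic type of $W:=\loc(w_1/k)$ is $G$-invariant. As $w_1$ is independent from $\gamma_1$, this type is also realised by $w_0$. Thus $G$ acts rationally on $W$. By Weil's theorem \cite{We} we may take the action to be regular, and we factor out its kernel. Adjoin $t_2,\dots,t_l$ to $k$, so that $z_1$ becomes interalgebraic with $x_1$. The generic point $(x_0,t_1,x_1)$ of $V$ now satisfies Definition~\ref{d:nilp}, except that $G$ is not known to be nilpotent.

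Rename this point $(a,g,b)$, and put $\gamma:=\gamma_1$. The interalgebraicities give local biholomorphisms under which $f_t$ becomes the action of some $\gamma(t)\in G$, with $\gamma(g)=\gamma$. The field $\zeta_v$ is then induced by $\gamma(t)^{-1}\partial_v\gamma(t)\in\operatorname{Lie}(G)$. So the elements $\gamma^{-1}\gamma(t)$ lie in a connected Lie subgroup which is nilpotent of class $c$, and its Zariski closure has the same class. The $\gamma(t)$ are Zariski dense in $\Gamma:=\loc(\gamma/k)$. Therefore $\langle\Gamma^{-1}\Gamma\rangle$, which is a connected algebraic subgroup over $k$, is nilpotent of class at most $c$. Replace $G$ by this subgroup and $\gamma$ by $\gamma_0^{-1}\gamma$, where $\gamma_0\in\Gamma(k)$.

(ii) Here $c_l$ codes a birational map, an alternating word in $l$ independent conjugates of $\gamma$. Let $p_l$ be its type. Since $p_l$ and $p_{l+1}$ have equal dimension, $\gamma'p_l=p_{l+1}$ for every conjugate $\gamma'$ of $\gamma$. So the conjugates lie in one left coset of the stabiliser $H$ of $p_l$ in $\Bir(X)$, and this coset is defined over $k$. Every element of $H$ is a quotient of two realisations of $p_l$. Thus $H$ is a constructible group, hence an algebraic subgroup of $\Bir(X)$. Conclude by applying the last paragraph of the proof of (i) to $H$.
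\end{proof}

In the infinite-dimensional case, powers of the triangle have large abelian rank.

\begin{lemma}\label{l:growth}
Suppose $\g$ is nilpotent and infinite-dimensional, of rank $\rho$. Let $k'$ be as in Lemma~\ref{l:rank}, and let $L:=\alg{k_1k'}\subseteq E$. There are $p,c_0\in\N$ such that the following holds for all $m$. Let $\iota_{ij}$, for $1\le i\le m$ and $1\le j\le p$, be $k_1$-embeddings of $E$ into a common field, with $\iota_{i1},\dots,\iota_{ip}$ agreeing on $L$. Put $x:=(\iota_{ij}a)$ and $y:=(\iota_{ij}b)$. Suppose $\trd(x/k_1)$ has its largest possible value, $m(\dim X+(p-1)\rho)$. Then $(x,g,y)$ is an algebraic triangle over $k$ of abelian rank at least $m-c_0$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{l:tangent} and~\ref{l:rank}, $\g_1$ kills $L$ and contains an $E$-basis $v_1,\dots,v_\rho$ of $\Der(E/L)$. So $\h:=L\g_1$ is a nilpotent Lie algebra over $L$. We check that it is finite-dimensional (see also \cite{MP}). The $L$-linear map $u\mapsto([v_j,u])_j$ sends each term of the lower central series into the $\rho$-th Cartesian power of the next, so it is enough to bound its kernel. Suppose $u_0=\sum_{i\ge1}h_iu_i$ with $h_i\in E$, where all the $u_i$ lie in the kernel and $u_1,u_2,\dots$ are $E$-independent. Then $v_j(h_i)=0$ for all $j$, so $h_i\in L$. The kernel therefore has dimension at most $\rho$. Set $p:=\dim_L\h$.

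Let $\mathfrak i$ be an ideal of $\h$ maximal such that the image $\g'$ of $\g_1$ in $\h/\mathfrak i$ is infinite-dimensional over $k_1$. The centre of $\h/\mathfrak i$ is non-zero, so $\g'$ is finite-dimensional modulo this centre. Hence $c_0:=\dim_{k_1}[\g',\g']$ is finite.

We use the following twice. Let $F\subseteq F'$ be fields with $F$ algebraically closed, let $w_1,\dots,w_q$ be $F$-independent vectors over $F'$, and let $\iota_1,\dots,\iota_q$ be $F$-embeddings of $F'$ into $\C$ with independent images. Then the $q$ vectors $(\iota_1w_i,\dots,\iota_qw_i)$ are $\C$-independent. Indeed, by linear disjointness each successive embedding shrinks the space of linear relations, until this space is zero.

The assumed value of $\trd(x/k_1)$ also bounds $\trd(x/k)$ and $\trd(y/k)$, so $(x,g,y)$ is an algebraic triangle. Its Lie algebra is spanned by the diagonal copy of $\g_1$, in which $v$ takes the value $(\iota_{ij}(va))$ at $x$. Let $\h_i$ be the extension of scalars of $\h$ along $\iota_{i1}:L\to\C$. By the observation above with $F'/F=E/L$, evaluation at $x$ is injective on $\bigoplus_i\h_i$. So the abelian rank is the codimension of the span of $[\g_1,\g_1]$ in the span of $\g_1$, taken inside $\bigoplus_i\h_i$. This codimension does not increase on factoring out $\mathfrak i$. In the quotient the first span has dimension at most $c_0$. The second has dimension at least $m$, by the observation with $F'/F=L/k_1$.
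\end{proof}

\section{Correspondence triangles}\label{s:setup}

We use Hrushovski's coarse pseudofinite dimension \cite{Hr}, as in \cite[Section~2]{BZ1}, but in a language rich enough to define the auxiliary objects we construct.

\begin{fact}[\cite{CLR,CM}]\label{f:int}
If $h(u,t)$ is semialgebraic, and integrable in $t$ for each $u$ in a semialgebraic set, then $u\mapsto\int_0^1h(u,t)\,dt$ is definable in $\R_{\mathrm{an},\exp}$.
\end{fact}

Let $\mathcal R$ be the expansion of the real field by the countably many such functions with data defined over $\mathbb Q$. It is o-minimal, since $\R_{\mathrm{an},\exp}$ is \cite{DM}. Equip the hereditarily finite sets over $\C$ with membership, cardinality, the field operations, the structure $\mathcal R$ on $\R$, and Skolem functions. We work in an ultrapower of this structure by a non-principal ultrafilter $\U$ on $\N$. It is $\aleph_1$-saturated and contains $\K:=\C^\U$. Parameter sets are countable. One of them, the \emph{base}, is named by constants and omitted from the notation; we enlarge it when convenient.

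Fix an infinite $\xi\in\N^\U$ in the base. For an internal set $S$, let $\bdl(S)$ be the standard part of $\log_\xi|S|$, and extend $\bdl$ to countable intersections by taking infima. Let $\bdl(a/C)$ be the value of $\bdl$ on the type of $a$ over $C$. \emph{All tuples and parameters are assumed to have finite $\bdl$.} We write $a\dind_CB$ if $\bdl(a/CB)=\bdl(a/C)$. The following standard properties \cite[Section~2]{BZ1} are used without comment.
\begin{itemize}
\item $\bdl(ab/C)=\bdl(a/Cb)+\bdl(b/C)$. Hence $\dind$ is symmetric and transitive.
\item A non-empty intersection $S$ of $C$-definable sets contains some $a$ with $\bdl(a/C)=\bdl(S)$. Hence types have $\dind$-independent extensions.
\end{itemize}

Because of the Skolem functions, $\dcl(C)$ is an elementary substructure, and $k_C:=\K\cap\dcl(C)$ is algebraically closed. Put $k:=k_\emptyset$. For a tuple $a$ from $\K$, put $\dim(a/C):=\trd(a/k_C)$.

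\begin{lemma}\label{l:coheir}
Given $a$ and $C\subseteq C'$, there is $a'\equiv_Ca$ with $a'\dind_CC'$ and $\dim(a'/C')=\dim(a/C)$.
\end{lemma}
\begin{proof}
Choose $a'$ with type over $C'$ finitely satisfiable in $\dcl(C)$. Let $c$ be a tuple from $\dcl(C')$, and let $q\in\mathbb Q$. If $c$ lies in a $Ca'$-definable set of size at most $\xi^q$, or satisfies a non-trivial polynomial over $k_C(a')$, then the same holds with $a'$ replaced by a tuple from $\dcl(C)$. Both assertions follow by symmetry.
\end{proof}

A tuple $g$ is in \emph{weak general position} (\emph{wgp}) if $g\dind C$ implies $\dim(g/C)=\dim(g)$. It has \emph{gap} $\eps>0$ if the same conclusion follows from $\bdl(g/C)>\bdl(g)-\eps$.

\begin{lemma}\label{l:gap}
For any tuple $g$ from $\K$ there is $c$ with $\bdl(c)=0$ over which $g$ has a gap. If $g$ is wgp, then it has a gap over the base.
\end{lemma}
\begin{proof}
Call $\bdl(g)-\bdl(g/c)=\bdl(c)-\bdl(c/g)$ the \emph{cost} of $c$. If $c_1\dind_gc_2$, the cost of $c_1c_2$ is at most the sum of the two costs. Let $d$ be least such that $\dim(g/c)=d$ for tuples $c$ of arbitrarily small cost. Choose $\eps>0$ such that $\dim(g/c)\ge d$ whenever $c$ costs less than $2\eps$. Fix $c_1$ of cost less than $\eps$ with $\dim(g/c_1)=d$, and let $c$ be the code of $\loc(g/k_{c_1})$.

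Let $c_2$ be another such tuple, conjugated so that $c_1\dind_gc_2$. Then $\dim(g/c_1c_2)=d$, so $g$ has the same locus over $k_{c_1}$ and $k_{c_2}$, and $c\in\dcl(c_2)$. This gives $\bdl(c/g)=0$. Since $c_2$ may have arbitrarily small cost, $c$ has cost zero. So $\bdl(c)=0$, and $g$ has gap $\eps$ over $c$. If $g$ is wgp, then $d=\dim(g/c)=\dim(g)$, so it has gap $\eps$ over the base.
\end{proof}

\begin{definition}
A \emph{triangle} is a triple $(a,g,b)$ of tuples from $\K$ such that
\begin{itemize}
\item $g$ is wgp;
\item $a\dind g$ and $b\dind g$;
\item $a$ and $b$ are interalgebraic over $k(g)$.
\end{itemize}
\end{definition}

A triangle is an algebraic triangle over $k$, and satisfies $\bdl(a)=\bdl(b)$.

\section{Nilpotence}\label{s:nilp}

We iterate polynomial partitions of small degree, in the manner of \cite{ST}.

\begin{fact}[{\cite[proof of Theorem~4.1]{GK}}]\label{f:GK}
For a finite multiset $S$ in $\R^\rho$ and $j\ge1$, there are $\rho j$ non-zero polynomials of degree $O_\rho(2^j)$ which take each vector of strict signs on at most $2^{-\rho j}|S|$ points of $S$.
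\end{fact}

\begin{fact}[{\cite[Theorem~1.1]{BaBa}}]\label{f:signs}
On a semialgebraic set of dimension $e$, any $s$ polynomials of degree at most $r$ take $O((sr)^e)$ sign vectors. The constant depends only on the complexity of the set.
\end{fact}

Identify $\K$ with $(\R^\U)^2$. Semialgebraic sets and maps over $\R^\U$ are understood to have standard complexity. Fix a rational $\sigma>0$. For $j\in\N^\U$ with $2\le j\le\sqrt{\log\xi}$, put $T:=\lfloor\sigma\log_2\xi/j\rfloor$. As $\bdl(j)=0$, we may add $j$ to the base.

A \emph{$j$-tree} $\tau$ consists of a semialgebraic map $\phi$ and an internal decision tree of depth $T$, each node of which tests the signs of $O(j)$ polynomials of degree $O(2^j)$. The implied constants are standard, but may depend on $\tau$. We write $\tau(x)$ for the leaf reached by $\phi(x)$. Finitely many $j$-trees, run in parallel, form a $j$-tree. By Fact~\ref{f:signs}, a semialgebraic set of dimension $e$ meets at most $O(j2^j)^{eT}$ leaves. So if $x$ lies in such a set, and both the set and $\tau$ are defined over $C$, then
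\begin{equation}\label{e:leaves}
\bdl(\tau(x)/C)\le e\sigma\bigl(1+O(j^{-1}\log j)\bigr).
\end{equation}

Now let $j$ be infinite, so that the error term disappears. Let $\cell(x/C)$ be the set of all $\tau(x)$ with $\tau$ a $j$-tree defined over $C$, and put
\[\kappa(x):=\inf_{C\dind x}\bdl(x/C,\cell(x/C)).\]

\begin{lemma}\label{l:kappa}
Adding to the base parameters independent from $x$ does not change $\kappa(x)$, and in this way we can arrange that $\bdl(x/\cell(x))=\kappa(x)$. If $(x,g,y)$ is a triangle, then $\kappa(x)=\kappa(y)$.
\end{lemma}
\begin{proof}
The quantity being minimised does not increase as $C$ grows. Given countably many sets $C_i\dind x$, we may conjugate them over $x$ to be independent over $x$, and then $\bigcup_iC_i\dind x$. This proves the first assertion. For the second, it follows that we may restrict to sets $C$ containing $g$. Over such $C$, each of $x,y$ is a semialgebraic function of the other. So $\cell(x/C)=\cell(y/C)$, and $C\dind x$ if and only if $C\dind y$.
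\end{proof}

\begin{lemma}\label{l:gain}
Let $(x,g_i,y_i)$ be finitely many triangles, each $g_i$ having dimension $D$ and a gap greater than $2D\sigma$. Suppose they are algebraic triangles over some $k_0\subseteq k$ with $\trd(g_i/k_0)=D$, and that their Lie algebras over $k_0$ together generate a Lie algebra of rank at least $\rho\ge1$. Then $\kappa(x)\le\bdl(x)-\rho\sigma/2$ for some choice of infinite $j$.
\end{lemma}
\begin{proof}
Take a definable set $S\ni x$ with $\bdl(S)\le\bdl(x)+\sigma/2$. For each $j$ and each set $J$ of $\rho$ real co-ordinates, build a $j$-tree $\tau_{J,j}$ by applying Fact~\ref{f:GK}, at each node, to the $J$-projections of the points of $S$ which reach it. The Skolem functions make this definable uniformly in $j$. Say that a tree \emph{catches} $x$ if one of the polynomials tested on $x$ vanishes there.

Suppose $j$ is standard and large, and every $\tau_{J,j}$ catches $x$. Let $c:=(\tau_{J,j}(x))_J$. Any $\rho$ real co-ordinates of $x$ are then algebraically dependent over $k_c$, so $\dim(x/c)<\rho$. On the other hand, $x$ is a semialgebraic function of $g_i$ over $y_i$, so it lies in a $y_i$-definable semialgebraic set of dimension at most $2D$. By \eqref{e:leaves}, for large $j$ the number $\bdl(c/y_i)$ is less than the gap of $g_i$. Hence $\dim(g_i/cy_i)=D$. Also $\dim(g_i/cx)=\dim(g_i/x)=D$. By Lemma~\ref{l:tangent}, all the Lie algebras are tangent to $\loc(x/k_c)$. So $\dim(x/c)\ge\rho$, a contradiction.

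By overspill, there are an infinite $j\le\sqrt{\log\xi}$ and a set $J$ such that $\tau_{J,j}$ does not catch $x$. The leaf of $x$ then contains at most $2^{-\rho jT}|S|$ points of $S$. Thus $\kappa(x)\le\bdl(S)-\rho\sigma$.
\end{proof}

The next proof passes repeatedly from a tuple to a pair of tuples in the same cell. The resulting cubes, with transformations acting on their faces, are modelled on those of Host and Kra \cite{HK}.

\begin{proposition}\label{p:nilp}
Let $(a,g,b)$ be a triangle in which $g$ has dimension $D$ and gap $\eps$. Then its Lie algebra $\g$ is nilpotent, of class at most $20D\bdl(a)/\eps$.
\end{proposition}
\begin{proof}
We may assume that $D\ge1$ and that $\eps$ is rational. Put $\sigma:=\eps/(5D)$. Let $k_0$ be the initial value of $k$, and let $V:=\loc(a,g,b/k_0)$. Suppose that some $c$-fold bracket of elements of $\g$ is non-zero, where $c\ge1$.

An \emph{$m$-cube} consists of a tuple $x=(x_\omega)_{\omega\in\{0,1\}^m}$ and triangles $(x,g_i,y_i)$, for $0\le i\le m$, over some extension of the base, with $y_i=(y_{i\omega})_\omega$. With the convention $\omega_0=1$, we require:
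\begin{enumerate}[(a)]
\item each $g_i$ has dimension $D$ and gap $3\eps/5$, and $g_0$ has gap $\eps$;
\item if $\omega_i=0$, then $y_{i\omega}=x_\omega$;
\item if $\omega_i=1$, then $(x_\omega,g_i,y_{i\omega})$ is generic in $V$ over $k_0$, and $(g_i,y_{i\omega})$ has the same locus over $\alg{k_0(x_\omega)}$ as $(g_0,y_{0\omega})$.
\end{enumerate}
Thus $(a,g,b)$ is a $0$-cube. From an $m$-cube on $x$ with $m\le c$, we will construct an $(m+1)$-cube on a tuple $xx'$ with
\begin{equation}\label{e:step}
\bdl(xx')\le2\bdl(x)-2^{m-1}\sigma .
\end{equation}
The ratio $\bdl(x)/2^m$ then falls by at least $\sigma/4$ at each of $c+1$ steps. So $(c+1)\sigma/4\le\bdl(a)$, which proves the proposition.

\emph{Step 1: the rank.} The Lie algebra of $(x,g_i,y_i)$ over $k_0$ acts co-ordinatewise. It acts trivially at $\omega$ if $\omega_i=0$, and otherwise through the whole Lie algebra of $(x_\omega,g_i,y_{i\omega})$. By (c) and Lemma~\ref{l:jets}, for fixed $\omega$ the latter algebras all have the same jets at $x_\omega$.

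Let $\omega$ have $q\ge1$ non-zero entries. As $q\le c$, some $q$-fold bracket in the Lie algebra of $(x_\omega,g_0,y_{0\omega})$ is non-zero at the point $x_\omega$. By matching jets, we get the same value at $x_\omega$ from a bracket having one entry from the Lie algebra of $(x,g_i,y_i)$ for each $i\ge1$ with $\omega_i=1$. This bracket is supported on the vertices $\omega'\ge\omega$. For $\omega=0$, use an element of the Lie algebra of $(x,g_0,y_0)$ which is non-zero at that vertex. These $2^m$ fields form a triangular system, so the Lie algebras together generate one of rank at least $2^m$. Lemma~\ref{l:gain} provides $j$ such that
\[\kappa:=\kappa(x)\le\bdl(x)-2^{m-1}\sigma .\]

\emph{Step 2: doubling.} Conjugating the pairs $(g_i,y_i)$ over $x$ preserves (a)--(c). So we may take them independent over $x$, and then $\bar g:=(g_0,\dots,g_m)\dind x$. By Lemma~\ref{l:kappa}, after adding to the base parameters independent from all these tuples, we have
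\[\bdl(x/\cell(x))=\bdl(y_i/\cell(y_i))=\kappa,\qquad\bdl(g_0/\cell(g_0))=\kappa(g_0).\]
The set $C:=\bar g\cup\cell(x/\bar g)$ contains $\cell(x)$ and each $\cell(y_i)$, and $\bdl(x/C)=\kappa$. Let $(x',y_0',\dots,y_m')$ be an independent copy of $(x,y_0,\dots,y_m)$ over $C$. Then $x'$ reaches the same leaf as $x$ in every $j$-tree over the base, so $\bdl(x'/x)\le\kappa$. Similarly $\bdl(y_i'/y_i)\le\kappa$. On the other hand,
\[\bdl(y_iy_i'/g_i)=\bdl(xx'/g_i)\ge\bdl(x)+\bdl(x'/Cx)=\bdl(x)+\kappa .\]
So each $(xx',g_i,y_iy_i')$ is a triangle, and $\bdl(xx')=\bdl(x)+\kappa$. This gives \eqref{e:step}.

\emph{Step 3: the new face.} Let $z:=\cell(g_0)$. By \eqref{e:leaves}, $\bdl(g_0/z)\ge\bdl(g_0)-2D\sigma$. So over $z$, the tuple $g_0$ has dimension $D$ and gap $3\eps/5$. We claim that $(xx',g_0,xy_0')$ is a triangle over $z$.

Since $z\subseteq\dcl(g_0)$, we have $xx'\dind zg_0$. Let $\ell$ be a finite tuple from $\cell(y_0)$. As $y_0$ is a semialgebraic function of $g_0$ over $x$, both $\ell$ and $z$ lie in $\cell(g_0/x)$. As $x\dind g_0$, it follows that
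\[\kappa(g_0)\le\bdl(g_0/xz\ell)\le\bdl(g_0/xz)\le\kappa(g_0).\]
Since $\ell\in\dcl(xg_0)$, this means $\bdl(\ell/xz)=0$. Therefore $\bdl(y_0'/xz)\le\bdl(y_0'/\cell(y_0))=\kappa$, and
\[\bdl(xy_0'/z)\le\bdl(x)+\kappa=\bdl(xy_0'/zg_0).\]
This proves the claim.

Finally, replace the triangles of Step~2 by conjugates over $xx'$ which are independent from $z$ over $xx'$, and add $z$ to the base. As $z\dind xx'$, they remain triangles with the same gaps, and $\bdl(xx')$ is unchanged. Together with $(xx',g_0,xy_0')$, indexed by $m+1$, they form an $(m+1)$-cube.
\end{proof}

\section{An entropy inequality of Bombieri-Pila type}\label{s:BP}

We show that a distribution on $\R^m$ which is almost invariant under a non-degenerate family of translations, of bounded dimension, has entropy superlinear in $m$. The geometric input is that of the determinant method \cite{BP,PW}: a small piece of a smooth manifold has a very thin convex hull. In place of a lattice we use the minimiser of an entropy functional, a device suggested by \cite{GGMT}.

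\begin{fact}[Yomdin-Gromov parametrisation, {\cite[Corollary~5.2]{PW}}]\label{f:YG}
Given $q\ge1$ and an $\mathcal R$-definable family of subsets of a bounded cube, each of dimension at most $d$, every member is covered by the images of $O(1)$ maps on $(0,1)^d$ of $C^q$-norm $O(1)$.
\end{fact}

We write $H$ for Shannon entropy, $I$ for mutual information, $\KL$ for relative entropy and $\|\cdot\|$ for the total variation norm. For a finitely supported probability measure $\mu$ on $\R^m$ and a compact symmetric convex set $K$, put
\[\Psi(\mu,K):=\sum_s\mu(s)\log\frac{\mu(s+K)}{\mu(s)} .\]
This lies between $0$ and $H(\mu)$, and increases with $K$. It is concave in $\mu$, because $u\log(v/u)$ is jointly concave.

\begin{lemma}\label{l:spread}
Let $K_2\subseteq K_1$ be compact symmetric convex sets. Let $T$ be a sub-stochastic kernel such that each $T(s,\cdot)$ is supported on $s+K_1$ and gives mass at most $\rho$ to every translate of $K_2$. If $\|\mu T-\mu\|\le9^{-m}/4$, then
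\[\Psi(\mu,K_1)-\Psi(\mu,K_2)\ge\tfrac12\log\tfrac1{2\rho}-m\log9 .\]
\end{lemma}
\begin{proof}
A translate of $2K$ is covered by $9^m$ translates of $K/2$, and on each of these the sum of $\mu(s)/\mu(s+K)$ is at most $1$. So for any positive measure $\nu$,
\[\sum_s\mu(s)\frac{\nu(s+2K)}{\mu(s+K)}\le9^m\|\nu\| .\]
With $\nu=\mu$ and $K=K_1$, Jensen's inequality gives $\Psi(\mu,2K_1)\le\Psi(\mu,K_1)+m\log9$. With $\nu=(\mu-\mu T)_+$ and $K=K_2$, Markov's inequality shows that, for a set of $s$ of measure at least $\frac12$,
\[\mu(s+K_2)\le2\,(\mu T)(s+K_2)\le2\rho\,\mu(s+2K_1).\]
For the remaining $s$, use $K_2\subseteq2K_1$.
\end{proof}

\begin{proposition}\label{p:BP}
Let $m\ge2$ and $d\ge1$, and let $\mathcal V$ be an $\mathcal R$-definable family of subsets of $\R^m$ of dimension at most $d$. Put $q:=\lfloor(m/2)^{1/d}\rfloor$ and $M:=mq/(5d)$. There is a constant $C$ with the following property. Let $S,S'$ be random points of $\R^m$ with finite range. Suppose $\Delta:=S'-S$ takes values in a member of $\mathcal V$, and lies in each affine hyperplane with probability at most $e^{-\alpha}$. Then
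\[M(\alpha-\log2)\le H(S)+C\bigl(I(\Delta;S)+I(\Delta;S')\bigr).\]
\end{proposition}
\begin{proof}
We may assume that $\mathcal V$ is closed under invertible affine maps. Choose large integers $\Lambda$, $n$, $\lambda$, $1/p_0$, $C$, in this order, depending only on $\mathcal V$ and $d$. Put $\ell:=m\lambda$.

For a non-empty subset $B$ of the range of $\Delta$, let $K_B$ be the convex hull of $B-B$. Conditionally on $\Delta\in B$, let $\mu_B$ and $\mu'_B$ be the laws of $S$ and $S'$, and let $I_B$ be the value of $I(\Delta;S)+I(\Delta;S')$. Choose $B$ to minimise
\[\Phi(B):=\Psi(\mu_B,\ell K_B)+C\,I_B+M\log\frac1{\mathbb P(\Delta\in B)} .\]
The minimum is at most the right-hand side of the desired inequality. Measure subsets of $B$ by their conditional probability. If some hyperplane has measure at least $\frac12$, then $\mathbb P(\Delta\in B)\le2e^{-\alpha}$ and we are done. We suppose that there is no such hyperplane, and derive a contradiction.

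Let $B'\subsetneq B$ have measure $p>0$. Then $\Phi(B)\le p\,\Phi(B')+(1-p)\Phi(B\setminus B')$. Apply the concavity and monotonicity of $\Psi$, the chain rule for $I$, and the bound $p\log(e/p)$ on binary entropy. After division by $p$, this gives
\begin{equation}\label{e:min}
\begin{split}
&\bigl[\Psi(\mu_{B'},\ell K_B)-\Psi(\mu_{B'},\ell K_{B'})\bigr]\\
&\qquad+C\bigl[\KL(\mu_{B'}\|\mu_B)+\KL(\mu'_{B'}\|\mu'_B)\bigr]\le M\log(e/p).
\end{split}
\end{equation}
Both brackets are non-negative, and \eqref{e:min} also holds for $B'=B$. Call $B'$ \emph{heavy} if $p\ge p_0$. By Pinsker's inequality, heavy sets satisfy $\|\mu_{B'}-\mu_B\|,\|\mu'_{B'}-\mu'_B\|\le\beta$, where $\beta\to0$ as $C\to\infty$.

For heavy $B_0$ and $B_i$, let $T_i$ be the kernel which passes from $S$ to $S'$ conditionally on $\Delta\in B_i$, and then from $S'$ back to $S$ conditionally on $\Delta\in B_0$. Mass is discarded wherever a conditional law is undefined. This kernel moves points by elements of $B_i-B_0$, and $\|\mu_BT_i-\mu_B\|\le4\beta$. Let $T$ be any average of products of at most $\ell$ such kernels, and let $B'$ be heavy. Then $\|\mu_{B'}T-\mu_{B'}\|\le(4\ell+2)\beta\le9^{-m}/4$. Suppose each $T(s,\cdot)$ gives mass at most $\rho$ to every translate of $\ell K_{B'}$. Lemma~\ref{l:spread} and \eqref{e:min} then yield
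\begin{equation}\label{e:rho}
\tfrac12\log\tfrac1{2\rho}\le M\log(e/p)+m\log9 .
\end{equation}

By our supposition, the volumes of parallelepipeds of measure at least $\frac12$ have positive infimum. After a linear change of co-ordinates and a translation of $S'$, we may therefore assume that $[-1,1]^m$ has measure at least $\frac12$, but no parallelepiped of volume less than $1$ does. Let $Q:=[-\Lambda,\Lambda]^m$.

\emph{Case 1: $Q$ has measure less than $\frac34$.} By symmetry we may assume that $B_1:=\{x\in B:x_1>\Lambda\}$ has measure at least $\frac1{8m}$. Let $B'=B_0:=B\cap[-1,1]^m$, and let $T$ be the average of $T_1^t$ over $0\le t<\lambda$. Each step raises the first co-ordinate by at least $\Lambda-1$, while $\ell K_{B'}$ has width at most $4\ell$ in that co-ordinate. So we can take $\rho=4m/(\Lambda-1)+1/\lambda$. As $p\ge\frac12$, this contradicts \eqref{e:rho} for large $\Lambda$.

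\emph{Case 2: $Q$ has measure at least $\frac34$.} Implied constants here may depend on $\Lambda$, but not on $n$ or $\lambda$. Choose $r=r(\Lambda,m)>0$ such that the points of $Q$ within $2r$ of any hyperplane lie in a box of volume less than $1$, and so have measure less than $\frac12$. Cut $Q$ into cubes of diameter at most $\min(r,1/\ell)$. For small $p_0$, the heavy cubes have total measure at least $\frac12$. So their centres are not all within $r$ of a hyperplane, and we can choose centres $c_0,\dots,c_m$ among them with $|\det(c_i-c_0)|\ge r^m$. Let $B_i$ be the part of $B$ in the $i$-th chosen cube, and let $T$ be the average of $T_1^{t_1}\cdots T_m^{t_m}$ over $0\le t_i<\lambda$. Such a product moves points by $\sum t_i(c_i-c_0)$, with an error of norm at most $1$.

Apply Fact~\ref{f:YG} to the part in $Q$ of the relevant member of $\mathcal V$, and cut each domain into $n^d$ equal cubes. The image of one of them contains a set $B'\subseteq B$ of measure $p\gg n^{-d}$, which is heavy for small $p_0$. On this cube the map is within $O(n^{-q})$ of its Taylor polynomial of degree $q-1$. That polynomial takes values in an affine subspace of dimension less than $q^d\le m/2$. So $K_{B'}$ lies in a box with all sides $O(1)$, and at least $m/2$ sides $O(n^{-q})$.

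For $\lambda\ge n^q$, an $O(1)$-neighbourhood of $\ell K_{B'}$ therefore has volume $O(\lambda^mn^{-qm/2})$. Counting points of the lattice spanned by the $c_i-c_0$, we can take $\rho=O(n^{-qm/2})$. Now \eqref{e:rho} reads
\[\tfrac{qm}4\log n\le\tfrac{qm}5\log n+O(1),\]
which is false for large $n$.
\end{proof}

\section{Finite dimension}\label{s:main}

We return to the setting of Section~\ref{s:setup}.

\begin{proposition}\label{p:abrank}
Let $(x,g,y)$ be a triangle of abelian rank $e$, in which $g$ has dimension $D\ge1$ and gap $\eps$. Then $e^{1+1/(2D)}\le O_D(1+\bdl(x)/\eps)$.
\end{proposition}
\begin{proof}
We may assume $e\ge2D+2$. Add $\alg{k(x)}\cap\alg{k(y)}$ to the base. This preserves the triangle and the gap, and does not increase $\bdl(x)$. Take the varieties and forms given by Lemma~\ref{l:forms}.

By semialgebraic triangulation, each of $x,y,g$ has a semialgebraically contractible open neighbourhood in the smooth locus of its variety, defined over the base, on which the forms are regular. Integrate along the contractions. By the choice of $\mathcal R$, we obtain $\mathcal R$-definable maps $\psi,\psi',\phi$ to $\K^e$ with differentials $(\alpha_i)$, $(\beta_i)$, $(\theta_i)$. The function $\psi'-\psi-\phi$ is locally constant on the smooth part of $V$ where it is defined. So it takes finitely many values, all in $k^e$. After translating $\phi$, we have
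\[\psi'(y)-\psi(x)=\phi(g).\]

Choose a rational $\eps'$ between $\eps/(3D)$ and $\eps/(2D)$. The least dimension of a set containing $g$ and $\mathcal R$-definable over $\dcl(\emptyset)$ is at most $2D$. As long as some parameter lowers this dimension while lowering $\bdl(g)$ by less than $\eps'$, add it to the base, choosing it independent from $xy$ over $g$. This happens at most $2D$ times. Afterwards $g$ is still generic in $Y$, we still have $x\dind g$ and $y\dind g$, and $\bdl(x)$ is unchanged.

Let $Z\ni g$ be a $C^1$-cell over the base, of this least dimension, in the domain of $\phi$. For $z\in Z$, let $P_z$ be the real affine span of the germ of $\phi|_Z$ at $z$. Then $P_{z'}\subseteq P_z$ for $z'$ near $z$. Shrinking $Z$ so that $\dim P_z$ is constant, we may assume that $P_z=P$ is constant. Put $m:=\dim P$.

We claim that $m\ge e-D$; the argument is that of Ax \cite{Ax}. The $c\in\K^e$ for which $c\cdot\phi$ is constant on $Z$ form a subspace over $k$ of dimension at least $e-m$. The corresponding closed forms $c\cdot\theta$ vanish on $TZ$. If $e-m>D$, then among these forms there is a relation $\omega_0=\sum_{i\ge1}u_i\omega_i$, where $\omega_1,\omega_2,\dots$ are independent over $k(Y)$ and the $u_i\in k(Y)$ are not all constant. Contracting $\sum du_i\wedge\omega_i=0$ with a vector $v$ tangent to $Z$ gives $\sum du_i(v)\,\omega_i=0$. Since $g$ is generic in $Y$, it follows that each $u_i$ is constant on $Z$ near $g$. By o-minimality $u_i(g)\in k$, and so by genericity $u_i$ is constant. This contradiction proves the claim.

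Let $\pi:\K^e\to(\R^\U)^m$ be a real linear map over the base which is bijective on $P$. Put $S:=\pi\psi(x)$ and $S':=\pi\psi'(y)$. The preimage in $Z$ under $\pi\phi$ of a hyperplane $\Pi$ has empty interior, hence smaller dimension. Therefore
\begin{equation}\label{e:hyp}
S'-S\in\Pi\quad\Longrightarrow\quad\bdl(g/\Pi)\le\bdl(g)-\eps' .
\end{equation}

Fix $\eta>0$. Choose a definable set $\Omega\ni(g,S,S')$, consisting of triples $(z,s,s')$ with $z\in Z$ and $s'-s=\pi\phi(z)$, whose three projections have $\bdl$ within $\eta$ of $\bdl(g)$, $\bdl(S)$, $\bdl(S')$. While some hyperplane contains $s'-s$ for more than $\xi^{-\eps'/2}|\Omega|$ of the remaining triples, delete those triples. This definable process uses at most $\xi^{\eps'/2}$ hyperplanes, each of which therefore has $\bdl(\Pi)\le\eps'/2$. By \eqref{e:hyp}, the final set $\Omega'$ contains $(g,S,S')$. Since $S\dind g$ and $S'\dind g$,
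\[\bdl(\Omega')\ge\bdl(g)+\bdl(S)=\bdl(g)+\bdl(S')\ge\bdl(\Omega)-2\eta .\]

Let $(z,s,s')$ be uniformly distributed on $\Omega'$. Each of the pairs $(z,s)$ and $(z,s')$ determines the triple. So, in units of $\log\xi$ and up to infinitesimals,
\[H(s)\le\bdl(x)+\eta,\qquad I(z;s)\le2\eta,\qquad I(z;s')\le2\eta .\]
In the same units, the hypothesis of Proposition~\ref{p:BP} holds with $\alpha=\eps'/2-2\eta$. The difference $s'-s$ is a function of $z$. It lies in $\pi\phi(Z)$, which is a member of a standard $\mathcal R$-definable family of dimension at most $2D$, independent of $\eta$. Apply Proposition~\ref{p:BP} by \L o\'s's theorem, and let $\eta\to0$. We obtain
\[\frac{m\lfloor(m/2)^{1/(2D)}\rfloor}{10D}\cdot\frac{\eps'}2\le\bdl(x),\]
and the result follows since $m\ge e-D$.
\end{proof}

\begin{theorem}\label{t:main}
Let $(a,g,b)$ be a triangle with $\dim(a/g)=\dim(a)$, as is the case if $a$ is wgp. Then its Lie algebra is finite-dimensional and nilpotent, so the conclusions of Lemma~\ref{l:group} hold. In particular, $\loc(a,g,b/k)$ is nilpotent. If $g$ has gap $\eps$, the group can be taken of class at most $20\dim(g)\bdl(a)/\eps$.
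\end{theorem}
\begin{proof}
By Lemma~\ref{l:gap} and Proposition~\ref{p:nilp}, the Lie algebra $\g$ is nilpotent of the stated class. Suppose it is infinite-dimensional. Let $\rho,k',p,c_0$ be as in Lemma~\ref{l:growth}. Choose a tuple $s$ with $\alg{k(s)}=k'$, so that $s\in\dcl(a)\cap\dcl(b)$.

We first note that
\begin{equation}\label{e:fibre}
a\dind_sC\quad\Longrightarrow\quad\dim(a/sC)=\rho .
\end{equation}
Indeed, by conjugating $C$ over $a$ we may assume $C\dind_sagb$. Then $g\dind aC$ and $g\dind bC$. So Lemma~\ref{l:tangent} applies to $k_{sC}$, and gives $\dim(a/sC)\ge\rho$. The reverse inequality follows from Lemma~\ref{l:rank}.

Given $m$, choose triples $(a_{ij},b_{ij},s_i)\equiv_g(a,b,s)$, for $1\le i\le m$ and $1\le j\le p$, in lexicographic order as follows.
\begin{itemize}
\item For $j=1$, take the copy given by Lemma~\ref{l:coheir}, independent over $g$ from all earlier choices. By hypothesis, $a_{i1}$ has dimension $\dim(a)$ over $g$ and those choices.
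\item For $j>1$, take a copy of $(a_{i1},b_{i1})$ over $gs_i$, independent over $gs_i$ from all earlier choices. Since $a\dind_sg$, it follows from \eqref{e:fibre} that $a_{ij}$ has dimension $\rho$ over $g$ and those choices.
\end{itemize}
Put $x:=(a_{ij})$ and $y:=(b_{ij})$. Then
\[\bdl(x/g)=\bdl(y/g)=m\bigl(\bdl(s)+p\,\bdl(a/s)\bigr).\]
This number also bounds $\bdl(x)$ and $\bdl(y)$ from above. So $(x,g,y)$ is a triangle, with $\bdl(x)\le mp\,\bdl(a)$.

The elementary maps taking $(g,a,b)$ to $(g,a_{ij},b_{ij})$ restrict to embeddings as in Lemma~\ref{l:growth}. So this triangle has abelian rank at least $m-c_0$. Proposition~\ref{p:abrank}, with $D=\dim(g)$, now gives $(m-c_0)^{1+1/(2D)}=O(m)$, which fails for large $m$.
\end{proof}

\begin{remark}
Theorem~\ref{t:main} answers \cite[Question~7.5]{BZ1} affirmatively. Given a correspondence triangle in the sense of that paper, name countably many pseudofinite sets whose intersection is its type, and take a realisation $(a,g,b)$ of maximal $\bdl$ in our language. By additivity, this realisation has the same dimensions and independences. The tuples $a$ and $g$ are wgp, because their original types meet every proper subvariety in a set of smaller $\bdl$. In particular the locus of the triple is unchanged, and so it is nilpotent. As the action in Definition~\ref{d:nilp} is faithful, $\gamma$ is interalgebraic with the code of its graph, and hence with the canonical base of $(a,b)$ over $\alg{k(g)}$, as required there.
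\end{remark}

\section{Finitary consequences}

In both proofs we take counterexamples for $\eta=1/i$ and form their ultraproduct. We put the resulting sets in the base, together with a field of definition for the given varieties and families.

\begin{proof}[Proof of Theorem~\ref{t:ES}]
Let $\xi:=N$. Choose $(a,g,b)\in V^\circ\cap(A\times B\times A')$ with $\bdl(a,g,b)\ge1+\bdl(B)$. Since $a$ and $b$ are interalgebraic over $k(g)$, condition (i) forces $\bdl(a)=\bdl(b)=1$ and $\bdl(g)=\bdl(B)$, with $a\dind g$ and $b\dind g$. By (ii), $a$ and $g$ are generic in $X$ and $Y$, and are wgp. So $(a,g)$ is generic in $X\times Y$, and $(a,g,b)$ is generic in $V$. By Theorem~\ref{t:main}, $V$ is nilpotent, contrary to hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bir}]
Let $\xi:=|A|$, and identify the members of $\mathcal F$ with the codes of their graphs. We have $\bdl(F*A)\le1$, and $\bdl(A\setminus Z)=1$ for every proper subvariety $Z$ of $X$ over $\K$.

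Let $g\in F$. By saturation, $A$ contains a sequence $a_1,a_2,\dots$ of points which are generic and independent over $k(g)$. The code $g$ is algebraic over finitely many of the pairs $(a_i,g(a_i))$, so $\bdl(g)<\infty$. By Lemma~\ref{l:gap}, $g$ is wgp over some $c$ with $\bdl(c)=0$.

Removing from $A$ all proper subvarieties over $k_{gc}$ leaves a set with $\bdl=1$. So there is $a\in A$ with $\bdl(a/gc)=1$ and $\dim(a/gc)=\dim X$. The point $b:=g(a)$ lies in $F*A$, so $\bdl(b)\le1=\bdl(b/gc)$. Thus $(a,g,b)$ satisfies the hypotheses of Theorem~\ref{t:main} over $c$. By Lemma~\ref{l:group}(ii), $g$ lies in a left coset, defined over $k_c$, of a connected nilpotent algebraic subgroup of $\Bir(X)$. This subgroup consists of words of bounded length in $\mathcal F$, so it lies in $\Aut(\K^n)$ if $\mathcal F\subseteq\Aut(\C^n)$.

The coset belongs to a constructible family of such cosets, and its parameter has $\bdl=0$. So $g$ lies in a definable set which is a union of at most $\xi^{\eps/2}$ cosets from one constructible family. There are only countably many definable sets, so by saturation finitely many of these unions cover $F$. By \L o\'s's theorem, for $\U$-almost all $i$ the set $F_i$ is covered by $O(|A_i|^{\eps/2})$ such cosets of bounded complexity. This contradicts the choice of the counterexamples.
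\end{proof}

\begin{thebibliography}{GGMT25}

\bibitem[Ax71]{Ax} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971).

\bibitem[BaBa12]{BaBa} S.~Barone and S.~Basu, \emph{Refined bounds on the number of connected components of sign conditions on a variety}, Discrete Comput. Geom. 47 (2012).

\bibitem[BB21]{BB} M.~Bays and E.~Breuillard, \emph{Projective geometries arising from Elekes-Szabó problems}, Ann. Sci. Éc. Norm. Supér. 54 (2021).

\bibitem[BDZ22]{BDZ2} M.~Bays, J.~Dobrowolski and T.~Zou, \emph{Elekes-Szabó for collinearity on cubic surfaces}, arXiv:2212.14059.

\bibitem[BDZ23]{BDZ1} M.~Bays, J.~Dobrowolski and T.~Zou, \emph{Elekes-Szabó for groups, and approximate subgroups in weak general position}, Discrete Anal. 2023:6.

\bibitem[BZ24]{BZ1} M.~Bays and T.~Zou, \emph{An asymmetric version of Elekes-Szabó via group actions}, arXiv:2408.14215.

\bibitem[BZ25]{BZ2} M.~Bays and T.~Zou, \emph{Non-expansion in polynomial automorphisms of $\C^2$}, arXiv:2506.23015.

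\bibitem[BP89]{BP} E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem[BGT11]{BGT} E.~Breuillard, B.~Green and T.~Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011).

\bibitem[CKRS26]{CKRS} S.~Cantat, H.~Kraft, A.~Regeta and I.~van Santen, \emph{Solvable automorphism groups of varieties}, arXiv:2605.13515.

\bibitem[CM11]{CM} R.~Cluckers and D.~J. Miller, \emph{Stability under integration of sums of products of real globally subanalytic functions and their logarithms}, Duke Math. J. 156 (2011).

\bibitem[CLR00]{CLR} G.~Comte, J.-M. Lion and J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. 44 (2000).

\bibitem[DM94]{DM} L.~van den Dries and C.~Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994).

\bibitem[ES12]{ES} G.~Elekes and E.~Szabó, \emph{How to find groups? (and how to use them in Erd\H{o}s geometry?)}, Combinatorica 32 (2012).

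\bibitem[GGMT25]{GGMT} W.~T. Gowers, B.~Green, F.~Manners and T.~Tao, \emph{On a conjecture of Marton}, Ann. of Math. 201 (2025).

\bibitem[GK15]{GK} L.~Guth and N.~H. Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann. of Math. 181 (2015).

\bibitem[HK05]{HK} B.~Host and B.~Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005).

\bibitem[Hru13]{Hr} E.~Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J. Form. Log. 54 (2013).

\bibitem[MP14]{MP} Ie.~O. Makedonskyi and A.~P. Petravchuk, \emph{On nilpotent and solvable Lie algebras of derivations}, J. Algebra 401 (2014).

\bibitem[PW06]{PW} J.~Pila and A.~J. Wilkie, \emph{The rational points of a definable set}, Duke Math. J. 133 (2006).

\bibitem[Pil96]{Pi} A.~Pillay, \emph{Geometric Stability Theory}, Oxford University Press, 1996.

\bibitem[ST12]{ST} J.~Solymosi and T.~Tao, \emph{An incidence theorem in higher dimensions}, Discrete Comput. Geom. 48 (2012).

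\bibitem[Wei55]{We} A.~Weil, \emph{On algebraic groups of transformations}, Amer. J. Math. 77 (1955).

\end{thebibliography}
\end{document}
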